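\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hd}{\widehat{d}}
\newcommand{\hexp}{\widehat{\exp}}
\DeclareMathOperator{\ind}{ind}

\newtheorem{teo}{Theorem}
\newtheorem*{teoi}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{lemmaa}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[Conjugate points and short geodesics]{Conjugate points and short geodesics in sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x$ be a point of a smooth $n$-dimensional sub-Riemannian manifold at which the distribution is a proper subspace of the tangent space. We prove that there are arbitrarily short normal geodesics from $x$, with no abnormal initial segment, that have arbitrarily many conjugate points. Thus the conjugate radius and the injectivity radius at a point are positive only if the structure is Riemannian there. Nothing is assumed about abnormal minimizers, the rank, or the regularity of $x$.

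More precisely, let $s\geq 2$ be the step at $x$. For every $N$, each neighborhood of $x$ contains an open set of points $y$ joined to $x$ by $N$ distinct nondegenerate geodesics $\gamma_1,\dots,\gamma_N$ with
$$\textrm{length}(\gamma_j)\asymp j^{1-1/s}\,d(x,y)\qquad\textrm{and}\qquad \textrm{index}(\gamma_j)\geq j/2-n.$$
The implied constants do not depend on $N$, and the exponent is optimal for every $s$. The geodesics are detected by the cohomology of the sublevel sets of the energy on a path space of the nilpotent approximation.
\end{abstract}

\maketitle

\section{Introduction}

How far can one follow a geodesic before meeting a conjugate point?

On a Riemannian manifold each point $x$ has a safe radius. Geodesics from $x$ that are shorter than this radius minimize length, have no conjugate points, and end at distinct points.

Sub-Riemannian geodesics are known to behave differently. Consider the structure defined on a connected $n$-manifold $M$ by smooth bracket generating vector fields $X_1,\dots,X_k$. We call $x$ a \emph{non-Riemannian point} if $X_1(x),\dots,X_k(x)$ do not span $T_xM$. The least length $s$ of the brackets needed to span it, the \emph{step} at $x$, is then at least two. Unit speed normal geodesics from such a point are parametrized by a noncompact cylinder of covectors, and in the classical examples large covectors produce early conjugate points.

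\begin{example}[Grushin planes]\label{ex:grushin}
For $s\geq2$ take $M=\R^2$, $x=0$ and
$$X_1=\partial_\xi,\qquad X_2=\xi^{s-1}\partial_\zeta .$$
Apart from the two horizontal rays, each geodesic from the origin oscillates around the $\zeta$-axis while drifting along it. The point $q=(0,1)$ can be reached after any number $j\geq1$ of half oscillations. Each of these advances by $1/j$, and by homogeneity has length $j^{-1/s}d(0,q)$. The geodesics from $0$ to $q$ therefore have lengths
$$j^{1-1/s}\,d(0,q),\qquad j=1,2,\dots$$
They collect more and more conjugate points as $j$ grows (see Section \ref{sec:sharp}). The dilations $(\xi,\zeta)\mapsto(r\xi,r^s\zeta)$ move any finite part of this picture into an arbitrarily small ball.
\end{example}

For contact structures this phenomenon is well understood through asymptotic expansions of the exponential map \cite{Agr96,EGK,Sac}. Lerario and Rizzi \cite{LR} proved that on a contact manifold the number of local geodesics from $x$ to nearby points is unbounded, and they note that their method applies to more general corank-one structures. Conjugate points can also be obtained from curvature bounds along a given geodesic \cite{BR}.

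Outside such special classes the main tool is Agrachev's compactness theorem \cite{Agr98}. If there are no nontrivial abnormal minimizers, the covectors of the minimizers of a given small length form a compact set. They cannot fill a cylinder, so some geodesics lose optimality arbitrarily soon. See \cite[Chapter 12]{ABB} for the consequences on the cut and conjugate loci. The assumption on abnormal minimizers is essential to this argument.

\begin{example}[The Martinet structure]\label{ex:martinet}
On $\R^3$ let $X_1=\partial_1$ and $X_2=\partial_2+y_1^2\partial_3$. All the covectors $(0,1,\lambda_3)$, $\lambda_3\in\R$, generate the same curve $t\mapsto(0,t,0)$, which is abnormal and minimizing for all times. So minimizing covectors need not form a compact set, and a large covector need not make a geodesic oscillate.
\end{example}

The same difficulty occurs in every Carnot group of step at least three. To our knowledge the following questions were open for general structures.
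\begin{itemize}
\item[(i)] Do conjugate points, and points where normal geodesics lose optimality, accumulate at every non-Riemannian point?
\item[(ii)] Can short geodesics have arbitrarily large Morse index, and can arbitrarily many of them share their endpoints?
\item[(iii)] How long must such geodesics be, compared with the distance between their endpoints?
\end{itemize}

Some care is needed in (i). The zero covector and the normal lifts of abnormal curves are critical for the exponential map for a trivial reason. The question is about geodesics with no abnormal initial segment, for which conjugate points record a degeneration of the second variation. The answer is affirmative.

\begin{teoi}[Conjugate points near the base point]
Let $x$ be a non-Riemannian point of any sub-Riemannian manifold. For every $\epsilon>0$ and every $m$ there is a normal geodesic from $x$, of length less than $\epsilon$ and with no abnormal initial segment, whose number of conjugate times is finite and at least $m$. Every punctured neighborhood of $x$ contains first conjugate points and cut points of such geodesics.
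\end{teoi}

In particular, a sub-Riemannian manifold without conjugate points in this sense is Riemannian. The theorem follows from a quantitative statement that also answers (ii) and (iii). We call a normal geodesic \emph{regular} if its initial covector is a regular point of the exponential map.

\begin{teoi}[Lengths and indices of short geodesics]
Let $x$ be a non-Riemannian point of step $s$. There is $C\geq1$ with the following property. For all $N$ and $\epsilon>0$ there is a nonempty open set of points $y$ that are joined to $x$ by regular geodesics $\gamma_1,\dots,\gamma_N$ of lengths $\ell_1<\dots<\ell_N<\epsilon$, such that
$$C\,j^{1-1/s}<\frac{\ell_j}{d(x,y)}<C\,(j+1)^{1-1/s}+\epsilon\qquad\textrm{and}\qquad\ind(\gamma_j)\geq\frac j2-n .$$
One can take $C=1$ if $s$ is even, or if all the weights at $x$ are odd.
\end{teoi}

None of these geodesics is minimizing. When $C=1$ the upper bounds are, up to $\epsilon$, the lengths of the non-minimizing geodesics in Example \ref{ex:grushin}. The same example shows that the exponent $1-1/s$ cannot be lowered.

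Since the geodesic equations cannot be integrated in general, we argue topologically. Let $\hF$ be the End-point map of the nilpotent approximation at $x$. For a suitable point $q\neq0$ we consider the sets
$$\Omega^L=\{u\in L^2([0,1],\R^k)\,|\,\hF(u)=q,\ \|u\|\leq L\}$$
with the weak topology. They are compact, and they may be very singular.

\begin{teoi}[The topology of the sublevel sets]
There is $\kappa>0$ such that, with $L_j=\kappa j^{1-1/s}$, the inclusion $\Omega^{L_j}\hookrightarrow\Omega^{L_{j+1}}$ is null-homotopic for every $j\geq1$. Nevertheless, $\Omega^{L_j}$ has nonzero reduced \v Cech cohomology in some degree at least $j/2-1$.
\end{teoi}

For generic vertical points of generic step-two Carnot groups, the topology of the sublevel sets of the energy was studied by Agrachev, Gentile and Lerario \cite{AGL}. There the End-point map is quadratic and the path space is smooth. They contract the whole path space by combining homogeneity with the concatenation argument of Ge \cite{Ge}, and our null-homotopy is a version of this contraction with control on the length. For the lower bound we apply Smith theory to an involution of $\Omega^L$. This is $u\mapsto-u$ when some weight is even, and $u(t)\mapsto u(1-t)$ when all weights are odd, as in Example \ref{ex:martinet}.

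A cohomology class therefore disappears between any two consecutive levels $L_j$, and it remains to hold a normal geodesic responsible for this. The minimax principles of \cite{BL,ABL} require a regular endpoint or a generic structure, and we have neither. Instead we penalize the constraint, which for minimizers is the mechanism behind the density results of \cite{RT,Agr09}. All the critical points of the penalized functional are normal geodesics. Struwe's monotonicity trick \cite{Str} controls their length, and analyticity lets us perturb them to regular ones. Regular geodesics then pass from the nilpotent approximation to $M$ by the inverse function theorem, as in \cite{LR}.

\subsection{Structure of the paper}
Section \ref{sec:prel} collects what we need on conjugate points and on the nilpotent approximation. The theorem on the sublevel sets is Theorem \ref{topology}, proved in Section \ref{sec:top}. In Section \ref{sec:geo} we turn cohomology classes into geodesics. The theorem on lengths and indices is Theorem \ref{main}, the one on conjugate points is Corollary \ref{conjugate}, and the optimality of the exponent is Proposition \ref{sharp}. Two lemmas on involutions are proved in the Appendix.

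\section{Preliminaries}\label{sec:prel}

\subsection{The End-point map and conjugate points}
Our general reference is \cite{ABB}. The fields $X_1,\dots,X_k$ need not be independent, so the setting includes all smooth sub-Riemannian structures, of constant or varying rank. Completeness is not needed.

Let $\HH=L^2([0,1],\R^k)$. The End-point map $F$, defined on an open subset of $\HH$, sends a control $u$ to the value at time one of the solution of
$$\dot\gamma=\sum_i u_iX_i(\gamma),\qquad\gamma(0)=x .$$
It is smooth, its second differential is compact, and $d(x,y)=\inf\{\|u\|\,|\,F(u)=y\}$. A control is \emph{abnormal} if it is a critical point of $F$. Every initial segment of an abnormal curve is abnormal.

On $T^*M$ put $h_i(z)=\langle z,X_i\rangle$ and $H=\frac12\sum h_i^2$. For $\lambda\in T_x^*M$ let $\lambda(t)$ be the integral curve of $\vec H$ starting at $\lambda$. Its projection $\gamma_\lambda(t)=\exp_x(t\lambda)$, $t\in[0,1]$, is a \emph{normal geodesic}. It has control $u_\lambda(t)=(h_i(\lambda(t)))_i$ and length $\ell(\lambda)=\|u_\lambda\|$. Its short initial segments are minimizing. If $\gamma_\lambda$ is not, the end of its longest minimizing initial segment is its \emph{cut point}.

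The covector $\lambda$ is \emph{regular} if $d_\lambda\exp_x$ is invertible. Since $\exp_x(\lambda)=F(u_\lambda)$, the control $u_\lambda$ is then not abnormal. A time $t\in(0,1]$ is \emph{conjugate} if $t\lambda$ is not regular.

We need the Lagrange multiplier rule together with its linearization. We use coordinates near $F(u)$ and identify $\HH$ with its dual.

\begin{lemma}\label{multiplier}
The solutions $(u,\eta)$ of $u=\eta\,d_uF$ are the pairs $(u_\lambda,\lambda(1))$. At such a pair, every solution $(v,\eta')$ of
\begin{equation}\label{eq:lin}
v=\eta\,d_u^2F(v,\cdot)+\eta'\,d_uF
\end{equation}
is a directional derivative of the map $\lambda\mapsto(u_\lambda,\lambda(1))$.
\end{lemma}

\begin{proof}
Given any $(u,\eta)$, transport $\eta$ backwards by the flow of $u$. This gives a curve $z$ in $T^*M$ with
$$\dot z=\sum_i u_i\vec h_i(z),\qquad z(0)\in T^*_xM,\qquad z(1)=\eta .$$
The usual formula for $d_uF$ reads $\eta\,d_uF=(h_i(z(\cdot)))_i$. So $u=\eta\,d_uF$ says that $u_i=h_i(z)$, which turns the equation of $z$ into $\dot z=\vec H(z)$.

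Let $z'$ be the derivative of $z$ in the direction $(v,\eta')$. Equation \eqref{eq:lin} says that $v_i=dh_i(z')$. Substituting this in the linearized equation of $z$ shows that $z'$ solves the linearization of $\dot z=\vec H(z)$. Since $z'(0)$ is tangent to $T^*_xM$, it is the required direction.
\end{proof}

If $u_\lambda$ is not abnormal, the second variation of the energy with fixed endpoints is
$$Q_\lambda(v)=\|v\|^2-\lambda(1)\,d^2_{u_\lambda}F(v,v),\qquad v\in\ker d_{u_\lambda}F .$$
This is a compact perturbation of $\|v\|^2$. Its negative inertia index $\ind(\lambda)$ is the \emph{Morse index} of $\gamma_\lambda$. A vector in $\ker Q_\lambda$ solves \eqref{eq:lin} for some $\eta'$, so Lemma \ref{multiplier} gives
\begin{equation}\label{eq:null}
\dim\ker Q_\lambda\leq\dim\ker d_\lambda\exp_x\leq n .
\end{equation}
The following weak form of the Morse index theorem is enough for us.

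\begin{lemma}\label{index}
Let $\lambda$ be regular, with a finite number $m$ of conjugate times. Then no initial segment of $\gamma_\lambda$ is abnormal, and $\ind(\lambda)\leq nm$.
\end{lemma}

\begin{proof}
The covector $t\lambda$ is regular for all small $t>0$, which proves the first assertion. Hence $Q_{t\lambda}$ and its domain depend continuously on $t\in(0,1]$. For small $t$ the form is positive definite, because its multiplier $t\lambda(t)$ tends to zero. By \eqref{eq:null} its index is locally constant away from conjugate times, and changes by at most $n$ across each of them.
\end{proof}

\subsection{The nilpotent approximation}
From now on $x$ is a non-Riemannian point. Fix privileged coordinates at $x$, with weights $1=w_1\leq\dots\leq w_n=s$ and standard basis $e_1,\dots,e_n$. Put $\delta_r(y)=(r^{w_1}y_1,\dots,r^{w_n}y_n)$ for $r\in\R$. We recall the following facts from \cite{Bel} and \cite[Chapter 10]{ABB}.

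The fields $X_i^r=r(\delta_{1/r})_*X_i$ extend to $r=0$, smoothly in $(r,y)$. The limits $\hX_i=X_i^0$ are bracket generating on $\R^n$, and the $j$-th component of $\hX_i$ is a weighted homogeneous polynomial of degree $w_j-1$. They generate a finite-dimensional nilpotent Lie algebra of complete vector fields. We write $\hF$, $\hexp$, $\hd$ for the End-point map from $0$, the exponential map at $0$ and the distance of this structure. Then
\begin{equation}\label{eq:dist}
r^{-1}d(x,\delta_ry)\longrightarrow\hd(0,y)\quad\textrm{as $r\to0^+$, locally uniformly in $y$.}
\end{equation}
The fields $\hX_i$ do not depend on $y_n$. Therefore a translate along $e_n$ of a trajectory is a trajectory with the same control.

\begin{lemma}\label{polynomial}
The nilpotent approximation has the following properties.
\begin{itemize}
\item[(a)] $\hF$ is defined on $\HH$, and $\hF(ru)=\delta_r\hF(u)$ for every $r\in\R$.
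\item[(b)] $\hF$ is weakly continuous on bounded sets. If $P_m$ are orthogonal projections of finite rank increasing to the identity, then the restrictions of $d_u\hF$ and $d^2_u\hF$ to $\ker P_m$ tend to zero in norm, uniformly for $u$ in bounded sets.
\item[(c)] $\hexp$ is defined and analytic on $T_0^*\R^n$, and its regular covectors are open and dense.
\item[(d)] If $\ell(\lambda)>0$, then $\hexp(\lambda)\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The control system is triangular. By induction on the weight, the $j$-th coordinate of the trajectory is the integral of $u^{\otimes w_j}$ against a bounded kernel. Thus
$$\hF_j(u)=\langle S_j,u^{\otimes w_j}\rangle$$
for a symmetric element $S_j$ of the Hilbert tensor power $\HH^{\otimes w_j}$. This gives (a). It also gives (b), because $P_m^{\otimes w_j}S_j\to S_j$, so that $\hF\circ P_m\to\hF$ in $C^2$ on bounded sets.

Along the Hamiltonian flow the control is bounded and the covector solves a linear equation, so the flow is complete. It is analytic because the Hamiltonian is a polynomial. Closed $\hd$-balls centered at $0$ are compact by (b), so $\hd$ is complete. Agrachev's theorem (\cite{Agr09}, \cite[Chapter 11]{ABB}) states that on a complete sub-Riemannian manifold an open dense set of points is reached from a given point by minimizers with regular covector. Hence the analytic function $\det d\hexp$ is not identically zero, and (c) follows.

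Finally, Lemma \ref{multiplier} and Euler's identity give $\|u_\lambda\|^2=\sum_jw_j\,\lambda(1)_j\,\hF_j(u_\lambda)$. This proves (d); compare \cite{LP}.
\end{proof}

\subsection{Concatenation and steering}
Let $B_L$ be the closed ball of radius $L$ in $\HH$, with the weak topology. It is compact and metrizable, and convergence in $B_L$ is uniform convergence of the primitives $\int_0^tu$. \emph{Bounded sets of controls carry this topology whenever we speak of their homotopy or cohomology.}

For $0<\tau<1$, let $u*_\tau v$ be the control equal to $\frac1\tau u(\frac t\tau)$ on $[0,\tau]$ and to $\frac1{1-\tau}v(\frac{t-\tau}{1-\tau})$ on $[\tau,1]$. Its flow is that of $u$ followed by that of $v$, and
\begin{equation}\label{eq:norm}
\|u*_\tau v\|^2=\frac{\|u\|^2}{\tau}+\frac{\|v\|^2}{1-\tau}.
\end{equation}
For $u\in B_a$ and $v\in B_b$, with $a+b>0$, we put
$$[u,v]_{a,b}=u*_{a/(a+b)}v\in B_{a+b},$$
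read as $v$ if $a=0$ and as $u$ if $b=0$. Looking at primitives, one sees that this is jointly continuous in $(a,b,u,v)$. The control $\bar u(t)=-u(1-t)$ generates the inverse of the flow of $u$.

The next lemma is the standard commutator construction behind the Chow--Rashevskii theorem.

\begin{lemma}\label{section}
For every $q\in\R^n$ there is a norm-continuous map $\sigma:\R^n\to\HH$ such that $\sigma(y)$ steers $y$ to $q$ in the nilpotent approximation, and $\|\sigma(y)\|=O(|y-q|^{1/s})$ on every compact set.
\end{lemma}

\begin{proof}
Let $Y$ be an iterated bracket of length $w$ of the $\hX_i$. By homogeneity its components of weight less than $w$ vanish, those of weight $w$ are constant, and the others vanish at $0$. So we can choose brackets $Y_j$ of length $w_j$, $j=1,\dots,n$, such that for each $w$ the vectors $Y_j(0)$ with $w_j=w$ are a basis of the coordinate subspace of weight $w$.

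By the Campbell--Hausdorff formula, an iterated commutator of constant controls gives a control $a_j$ whose flow is the time-one flow of $Y_j$ plus a combination of longer brackets. Put $a_j(t)=t^{1/w_j}a_j$ for $t\geq0$ and $a_j(t)=|t|^{1/w_j}\bar a_j$ for $t<0$. The flow of $a_j(t)$ fixes the coordinates of weight less than $w_j$, and translates those of weight $w_j$ by $tY_j(0)$. For bounded $t$ it moves the points of a compact set by $O(|t|)$.

Starting from $y$, apply $a_1(t_1),\dots,a_n(t_n)$ on $n$ equal time intervals. Choose the $t_j$ of weight one so that the coordinates of weight one become those of $q$, then do the same for the next weight, and so on. The $t_j$ are continuous in $y$. By induction they are $O(|y-q|)$ on compact sets, and the estimate follows.
\end{proof}

\section{The path space and its topology}\label{sec:top}

In this section we work in the nilpotent approximation. The endpoint $q$ is chosen as follows.
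\begin{itemize}
\item \emph{Even case:} some weight is even. Take $q=e_a$, where $a$ is the largest index with $w_a$ even.
\item \emph{Odd case:} all the weights are odd. Take $q=e_n$.
\end{itemize}
Thus $q=e_n$ if $s$ is even or all the weights are odd. We set
$$\Omega^L=\{u\in B_L\,|\,\hF(u)=q\},\qquad d_0=\hd(0,q),\qquad p=\frac{s}{s-1}.$$
The space $\Omega^L$ is compact, and it is nonempty exactly when $L\geq d_0$. Fix $u_0\in\Omega^{d_0}$.

Cohomology is \v Cech cohomology with coefficients in $\Z_2$. We call a class of degree $i\geq0$ \emph{essential} if it is nonzero and, when $i=0$, nonconstant.

\subsection{Contracting the sublevel sets}

\begin{propo}\label{contraction}
There is $\kappa\geq d_0$, with $\kappa=d_0$ if $q=e_n$, such that $\Omega^L\hookrightarrow\Omega^{L'}$ is null-homotopic whenever $L\geq d_0$ and $(L')^p\geq L^p+\kappa^p$.
\end{propo}

\begin{proof}
We first find $\kappa$ and a continuous family of controls $v_t$, $t\in[0,1]$, such that $v_t$ steers $\delta_tq$ to $q$ and
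$$\|v_t\|\leq b(t)\doteq\kappa(1-t^s)^{1/s}.$$
If $q=e_n$, take $\kappa=d_0$ and $v_t=(1-t^s)^{1/s}u_0$. This control steers $0$ to $(1-t^s)q$, hence by translation it steers $t^sq$ to $q$. Otherwise take $v_t=\sigma(\delta_tq)$. Since $|\delta_tq-q|\leq1-t^s$, Lemma \ref{section} provides $\kappa$.

For $u\in\Omega^L$ the control $tu$ steers $0$ to $\delta_tq$. Therefore
$$(u,t)\mapsto[tu,v_t]_{tL,\,b(t)}$$
is a homotopy through controls with endpoint $q$. It is constant for $t=0$, and it is the inclusion for $t=1$. Since $\frac1s+\frac1p=1$, H\"older's inequality bounds the norm by
\[tL+(1-t^s)^{1/s}\kappa\leq(L^p+\kappa^p)^{1/p}.\qedhere\]
\end{proof}

\subsection{Symmetries and cohomology}

\begin{teo}\label{topology}
Let $L_j=\kappa j^{1/p}$, $j\geq1$. The inclusion $\Omega^{L_j}\hookrightarrow\Omega^{L_{j+1}}$ is null-homotopic, and $\Omega^{L_j}$ has an essential class $\alpha_j$ of some degree $i_j\geq j/2-1$.
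\end{teo}

\begin{proof}
The first assertion is Proposition \ref{contraction}. For the second we treat the two cases separately.

\emph{Even case.} Here $\delta_{-1}q=q$, so $u\mapsto-u$ preserves $\Omega^L$. It has no fixed points, because $q\neq0$. The pair $\pm u_0$ is an odd map $S^0\to\Omega^{L_1}$. An odd map $S^{j-1}\to\Omega^{L_j}$ is null-homotopic in $\Omega^{L_{j+1}}$. It therefore extends to a hemisphere of $S^j$, and then by symmetry to an odd map $S^j\to\Omega^{L_{j+1}}$.

So for every $j$ there is an odd map $S^{j-1}\to\Omega^{L_j}$. In the notation of the Appendix, the class $\omega^{j-1}\in H_G^{j-1}(\Omega^{L_j})$ is nonzero, since its pullback to $\R P^{j-1}$ is. Lemma \ref{smith} gives an essential class of degree at least $j-1$.

\emph{Odd case.} Here $\delta_{-1}=-\mathrm{id}$, $q=e_n$ and $\kappa=d_0$. Put $(\iota u)(t)=u(1-t)$. If $\gamma$ is the trajectory of $u\in\Omega^L$, then
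$$t\mapsto q-\gamma(1-t)$$
is the trajectory of $\iota u$. Indeed, it is obtained by running $\gamma$ backwards, applying $\delta_{-1}$, and translating by $q$. So $\iota$ is an involution of $\Omega^L$. Let $Z$ be its fixed set, and put $l=2^{-1/p}L$.

We define a map on the join, $J:\Omega^l*\Omega^l\to\Omega^L$, by
$$J(v,v',\theta)=[\,av,\ b\,\iota v'\,]_{al,\,bl},\qquad a=\theta^{1/s},\quad b=(1-\theta)^{1/s},\quad\theta\in[0,1].$$
This control ends at $\theta q+(1-\theta)q=q$, and its norm is at most $(a+b)l\leq2^{1/p}l=L$. It does not depend on $v$ when $\theta=0$, nor on $v'$ when $\theta=1$. So $J$ is well defined and continuous. Moreover
$$\iota J(v,v',\theta)=J(v',v,1-\theta).$$

We claim that $v\mapsto J(v,v,\frac12)$ is a homeomorphism from $\Omega^l$ onto $Z$. It is continuous and injective on a compact space, with values in $Z$, so only surjectivity has to be checked. Any $u\in Z$ has the form $w*_{1/2}\iota w$, with $\|w\|=\|u\|/2$. Its trajectory satisfies $\gamma(t)=q-\gamma(1-t)$, so $\hF(w)=\gamma(\frac12)=q/2$. Hence $v=2^{1/s}w$ belongs to $\Omega^l$, and $u=J(v,v,\frac12)$.

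We now show by induction on $m\geq0$ that, if $2^m\leq(L/d_0)^p<2^{m+1}$, then $\Omega^L$ has an essential class of degree at least $2^m-1$. For $m=0$ the space $\Omega^L$ is nonempty and $Z\simeq\Omega^l$ is empty, so Lemma \ref{smith} applies in degree zero. For $m\geq1$, the inductive hypothesis gives an essential class on $Z\simeq\Omega^l$ of degree $i\geq2^{m-1}-1$. Lemma \ref{doubling}, applied to $J$, gives one on $\Omega^L$ of degree at least $2i+1\geq2^m-1$.

For $L=L_j$ we have $(L/d_0)^p=j$ and so $2^m>j/2$, which concludes the proof.
\end{proof}

Fix such classes $\alpha_j$, and define
$$c_j=\sup\{L\geq L_j\,|\,\alpha_j\textrm{ extends to }\Omega^L\}.$$
Since $\Omega^{L_j}=\bigcap_{L>L_j}\Omega^L$, the continuity of \v Cech cohomology shows that $\alpha_j$ extends to some higher level. It does not extend to $\Omega^{L_{j+1}}$, because it is essential and the inclusion is null-homotopic. Therefore
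\begin{equation}\label{eq:window}
L_j<c_j\leq L_{j+1}.
\end{equation}
In particular the sequence $c_j$ is strictly increasing.

\section{Geodesics}\label{sec:geo}

\subsection{From cohomology classes to geodesics}
We do not claim that $c_j$ is the length of a normal geodesic ending at $q$, since abnormal curves might account for the change of topology. They can be avoided if the endpoint is allowed to move.

\begin{propo}\label{realization}
For every $j\geq1$ and $\epsilon>0$ there is a neighborhood $V$ of $q$ with the following property. Every nonempty open set $W\subset V$ contains $\hexp(\lambda)$ for some regular covector $\lambda$ such that
$$|\ell(\lambda)-c_j|<\epsilon\qquad\textrm{and}\qquad\ind(\lambda)\geq i_j+1-n .$$
\end{propo}

\begin{proof}
Write $\alpha,i,c$ for $\alpha_j,i_j,c_j$. Fix $\rho>0$ so small that $c-3\rho>L_j$, and that every $\ell\geq0$ with $(c-2\rho)^2-\rho\leq\ell^2\leq(c+2\rho)^2$ satisfies $|\ell-c|<\epsilon$. Put $R=c+3\rho$. By \eqref{eq:norm} there is a small $\theta>0$ such that, writing $*$ for $*_{1-\theta}$,
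\begin{equation}\label{eq:tail}
\|u*v\|\leq\|u\|+\rho\qquad\textrm{if $\|u\|\leq R$ and $\|v\|\leq\theta$}.
\end{equation}
Let $V$ be an open neighborhood of $q$ on which $\|\sigma\|\leq\theta$, and let $W\subset V$ be open and nonempty.

\smallskip
\emph{Step 1: the penalized functional.} For $y\in W$ and $K>0$ put
$$f_K(u)=\|u\|^2+K|\hF(u)-y|^2,\qquad A_K^L=\{f_K\leq L^2\}.$$
The set $A_K^L$ is a compact subset of $B_L$. A control $u$ is critical for $f_K$ exactly when $u=\eta\,d_u\hF$ with $\eta=K(y-\hF(u))$. By Lemma \ref{multiplier} this means that $u=u_\lambda$ for a solution of
$$\Theta_K(\lambda)\doteq\hexp(\lambda)+\lambda(1)/K=y .$$
At such a point
\begin{equation}\label{eq:hess}
\tfrac12d_u^2f_K(v,v)=\|v\|^2-\lambda(1)\,d_u^2\hF(v,v)+K|d_u\hF v|^2 .
\end{equation}
If $v$ is in the kernel of this form, then $(v,-Kd_u\hF v)$ solves \eqref{eq:lin}. By Lemma \ref{multiplier}, $v$ is the derivative of $u_\lambda$ in a direction that lies in $\ker d_\lambda\Theta_K$. Hence all the critical points of $f_K$ are nondegenerate if $y$ is a regular value of $\Theta_K$.

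The set of pairs $(y,K)$ for which $y$ is a critical value of $\Theta_K$ is $\sigma$-compact. By the theorems of Sard and Fubini, we can fix $y\in W$ that is a regular value of $\Theta_K$ for almost every $K$. Since $|\hF-y|\leq R/\sqrt K$ on $A_K^R$, there is $K_0$ such that $\hF(A_K^R)\subset W$ for all $K\geq K_0$.

\smallskip
\emph{Step 2: reduction to finite dimension.} We use the reduction of Amann and Zehnder \cite{AZ}. Write $u=v+w$ with $v\in\mathrm{im}\,P_m$ and $w\in\ker P_m$, and let $\Psi=K|\hF-y|^2$. By Lemma \ref{polynomial}(b) we can choose $m$, locally independent of $K$, such that
$$\|\partial_w\Psi\|\leq R\quad\textrm{and}\quad\|\partial_w^2\Psi\|\leq1\qquad\textrm{for }\|v\|,\|w\|\leq2R .$$
For fixed $v$, the function $w\mapsto f_K(v+w)$ is then uniformly convex on $\{\|w\|\leq2R\}$, with positive radial derivative on the boundary. It has a unique critical point $w_K(v)$ there, which is its minimum and is smooth in $(v,K)$. Put
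$$g_K(v)=f_K(v+w_K(v)),\qquad\|v\|<2R .$$

Since $g_K(v)\geq\|v\|^2$, the sets $\{g_K\leq L^2\}$ are compact for $L\leq R$. Moving $w$ linearly to $w_K(v)$ is weakly continuous and does not increase $f_K$. So for $L\leq R$ it is a deformation retraction of $A_K^L$ onto the graph of $w_K$ over $\{g_K\leq L^2\}$. The critical points of $f_K$ in $A_K^R$ correspond to those of $g_K$ in $\{g_K\leq R^2\}$, with the same value, index and nullity. Consequently finite-dimensional Morse theory \cite{Mil} applies to the sets $A_K^L$.

\smallskip
\emph{Step 3: a minimax value.} Let $K\geq K_0$ and $L\leq R$. By \eqref{eq:tail} we have continuous maps
\begin{align*}
\varphi:\Omega^L&\to A_K^{L+\rho},&\varphi(u)&=u*\overline{\sigma(y)},\\
\psi:A_K^L&\to\Omega^{L+\rho},&\psi(u)&=u*\sigma(\hF(u)),
\end{align*}
whose formulas depend neither on $K$ nor on $L$.

The composition $\psi\varphi:\Omega^{c-3\rho}\to\Omega^{c-\rho}$ is homotopic to the inclusion. Indeed, let $v_\tau$ be equal to $\sigma(y)$ on $[\tau,1]$ and to zero elsewhere. The maps $u\mapsto(u*\bar v_\tau)*v_\tau$ join $\psi\varphi$ to $u\mapsto(u*0)*0$ inside $\Omega^{c-\rho}$. The last map runs $u$ on the interval $[0,(1-\theta)^2]$. Stretching this interval to $[0,1]$ decreases the norm and completes the homotopy.

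Extend $\alpha$ to a class $\alpha'$ on $\Omega^{c-\rho}$, and put $\beta_K=\psi^*\alpha'\in H^i(A_K^{c-2\rho})$. This class does not extend to $A_K^{c+2\rho}$. Otherwise, pulling an extension back by $\varphi$ would give a class on $\Omega^{c+\rho}$ that agrees with $\alpha'$ on $\Omega^{c-3\rho}$. It would extend $\alpha$, against the definition of $c$. Therefore
$$\mu(K)\doteq\sup\{L^2\,|\,L\geq c-2\rho,\ \beta_K\textrm{ extends to }A_K^L\}$$
satisfies $(c-2\rho)^2<\mu(K)\leq(c+2\rho)^2$. The first inequality is again the continuity of \v Cech cohomology.

When $K$ increases the sets $A_K^L$ shrink, and the classes $\beta_K$ restrict to one another. So $\mu$ is nondecreasing.

Suppose that the critical points of $f_K$ at the level $\mu(K)$ are nondegenerate. Then one of them has index $i+1$. If not, $H^{i+1}(A_K^b,A_K^a)$ would vanish for $a<\sqrt{\mu(K)}<b$ close enough to each other. An extension of $\beta_K$ to $A_K^a$ would then extend further to $A_K^b$, which is impossible.

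\smallskip
\emph{Step 4: the penalty is small.} This step is Struwe's monotonicity argument \cite{Str}. Since $\mu$ is nondecreasing and bounded, it is differentiable almost everywhere and $\int_{K_0}^\infty\mu'<\infty$. So $K\mu'(K)<\rho$ on a set of positive measure. Choose $K>K_0$ in this set such that $y$ is a regular value of $\Theta_K$.

By Steps 1 and 2, $f_K$ has finitely many critical points in $A_K^R$, all nondegenerate. For $K'$ near $K$ they continue to smooth branches of nondegenerate critical points of $f_{K'}$, each of constant index. By compactness these branches contain all the critical points in $A_{K'}^{c+2\rho}$. By Step 3, there are a branch $u(K')$ of index $i+1$ and a sequence $K'\downarrow K$ along which $\mu(K')=f_{K'}(u(K'))$. Put $u=u(K)$. As $\mu$ is differentiable at $K$ and $u$ is critical, we obtain
$$\mu(K)=f_K(u),\qquad\mu'(K)=|\hF(u)-y|^2 .$$
Hence $\|u\|^2=\mu(K)-K\mu'(K)$, and our choice of $\rho$ gives $|\,\|u\|-c\,|<\epsilon$.

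\smallskip
\emph{Step 5: conclusion.} By Step 1, $u=u_\lambda$ with $\hexp(\lambda)\in W$. The last term of \eqref{eq:hess} is nonnegative. So the form $\|v\|^2-\lambda(1)\,d^2_{u_\lambda}\hF(v,v)$ is negative definite on a subspace of $\HH$ of dimension $i+1$. This property is open in $\lambda$, and so are the conditions on the endpoint and on the length. By Lemma \ref{polynomial}(c) we may therefore replace $\lambda$ by a regular covector that satisfies all three. Intersecting the negative subspace with $\ker d_{u_\lambda}\hF$ gives $\ind(\lambda)\geq i+1-n$.
\end{proof}

\subsection{Geodesics on the manifold}
We can now prove the main result. Put $C=\kappa/d_0\geq1$. By Proposition \ref{contraction}, $C=1$ if $s$ is even or all the weights are odd.

\begin{teo}\label{main}
Let $x$ be a non-Riemannian point of step $s$, let $N\geq1$ and let $\epsilon>0$. There are a nonempty open set $W\subset\R^n$ and $r_0>0$ with the following property. For $0<r<r_0$, every $y\in\delta_r(W)$ is joined to $x$ by regular normal geodesics $\gamma_1,\dots,\gamma_N$ of lengths $\ell_1<\dots<\ell_N<\epsilon$, such that:
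\begin{itemize}
\item[(a)] $Cj^{1-1/s}<\ell_j/d(x,y)<C(j+1)^{1-1/s}+\epsilon$;
\item[(b)] $\ind(\gamma_j)\geq j/2-n$;
\item[(c)] $\gamma_j$ does not return to $x$ and has no abnormal initial segment;
\item[(d)] the number of conjugate times of $\gamma_j$ is finite and at least $j/(2n)-1$.
\end{itemize}
\end{teo}

\begin{proof}
By \eqref{eq:window} there are pairwise disjoint open intervals $I_1,\dots,I_N$ with
$$c_j/d_0\in I_j\subset\big(Cj^{1/p},\,C(j+1)^{1/p}+\epsilon\big).$$
Let $U_j$ be the set of regular covectors $\lambda$ of the nilpotent approximation such that
$$\hexp(\lambda)\neq0,\qquad\ell(\lambda)/\hd(0,\hexp(\lambda))\in I_j,\qquad\ind(\lambda)\geq j/2-n .$$
It is open, because the index is lower semicontinuous on regular covectors. So $\hexp(U_j)$ is open too. By Proposition \ref{realization}, the bound $i_j+1\geq j/2$ and the continuity of $\hd$, it is dense in a neighborhood of $q$. Hence the $N$ sets $\hexp(U_j)$ have a common point $y_0$. Choose $\lambda_j\in U_j$ with $\hexp(\lambda_j)=y_0$.

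Let $F^r$ and $\exp^r$ be the End-point map and the exponential map of the fields $X^r_i$ at $0$. They are jointly smooth in $r$ and in their argument, up to $r=0$. By the inverse function theorem there are smooth functions $\lambda_j(r,z)$, defined for $(r,z)$ near $(0,y_0)$, such that
$$\exp^r(\lambda_j(r,z))=z,\qquad\lambda_j(0,y_0)=\lambda_j .$$
These covectors are regular. For $r>0$ we have $F(ru)=\delta_rF^r(u)$. So $\delta_r$ carries the corresponding geodesics to regular geodesics $\gamma_j$ of $M$ from $x$ to $y=\delta_rz$. It multiplies lengths by $r$, and it preserves Morse indices and conjugate times. We check the required properties for $(r,z)$ close to $(0,y_0)$.

By \eqref{eq:dist}, the ratio $\ell_j/d(x,y)$ stays in $I_j$. This gives (a) and the ordering of the lengths, which are $O(r)$. The second variation and its domain vary continuously with $(r,z)$, since $d\hF$ is onto at $u_{\lambda_j}$. So the index does not drop, which is (b).

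The function $t\mapsto\det d_{t\lambda_j}\hexp$ is analytic and nonzero at $t=1$. Thus at each point of $[0,1]$ one of its derivatives is nonzero. By compactness and Rolle's theorem, every function that is $C^\infty$-close to it has finitely many zeros in $[0,1]$. Hence $\gamma_j$ has finitely many conjugate times. Lemma \ref{index} and (b) now give (d) and the absence of abnormal initial segments.

Finally, the smooth curve $t\mapsto\hexp(t\lambda_j)/t$ does not vanish on $[0,1]$. For $t>0$ this is Lemma \ref{polynomial}(d). At $t=0$ its value is the initial velocity, on which $\lambda_j$ takes the value $\ell(\lambda_j)^2>0$. This property is stable under $C^1$ perturbations of the geodesic that fix its initial point, so $\gamma_j$ does not return to $x$.
\end{proof}

\begin{coro}\label{conjugate}
Let $x$ be a non-Riemannian point. For all $m\geq1$ and $\epsilon>0$ there is a normal geodesic from $x$, of length less than $\epsilon$ and with no abnormal initial segment, whose number of conjugate times is finite and at least $m$. Its first conjugate point and its cut point lie in $B(x,\epsilon)\setminus\{x\}$.
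\end{coro}

\begin{proof}
Take $\gamma_N$ in Theorem \ref{main}, with $N=2n(m+1)$. By (a) it is not minimizing, so it has a cut point. The rest follows from (c) and (d).
\end{proof}

\begin{coro}\label{characterization}
For a point $x$ of a sub-Riemannian manifold the following are equivalent:
\begin{itemize}
\item[(a)] the structure is Riemannian near $x$;
\item[(b)] all sufficiently short normal geodesics from $x$ are minimizing;
\item[(c)] all sufficiently short regular geodesics from $x$ are free of conjugate times;
\item[(d)] for some $\epsilon>0$, the number of regular geodesics of length less than $\epsilon$ from $x$ to $y$ is bounded independently of $y$.
\end{itemize}
\end{coro}

\begin{proof}
It is classical that (a) implies the other three. If (a) fails, then $x$ is a non-Riemannian point, and Theorem \ref{main} contradicts each of them.
\end{proof}

\begin{remark}
By the ball-box theorem \cite{Bel}, for fixed $N$ the points of Theorem \ref{main} fill a definite fraction of the volume of every small ball centered at $x$. The proof gives no estimate of this fraction, nor of $r_0$, in terms of $N$.
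\end{remark}

\subsection{Optimality of the exponent}\label{sec:sharp}
We end by returning to Example \ref{ex:grushin}. It shows that the exponent $1-1/s$ in Theorem \ref{main} cannot be lowered, whether one asks for $j$ distinct geodesics or for a single geodesic with index of order $j$.

\begin{propo}\label{sharp}
On the Grushin plane of step $s$ there is a constant $C'$ such that, for all $y\neq0$ and $\Lambda\geq1$, at most $C'\Lambda^{s/(s-1)}$ normal geodesics from $0$ to $y$ have length at most $\Lambda\,d(0,y)$. The regular ones among them have index at most $C'\Lambda^{s/(s-1)}$.
\end{propo}

\begin{proof}
Covectors with zero $\zeta$-component give segments of the $\xi$-axis. At most one of these ends at $y$, and its index is zero. Up to the reflections $(\xi,\zeta)\mapsto(\pm\xi,\pm\zeta)$, every other nonconstant normal geodesic is the image under some $\delta_r$, $r>0$, of an arc $[0,T]$ of the unit speed curve
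$$\ddot\xi=-(s-1)\xi^{2s-3},\qquad\dot\zeta=\xi^{2s-2},\qquad\xi(0)=\zeta(0)=0,\quad\dot\xi(0)=1 .$$
Here $\dot\xi^2+\xi^{2s-2}=1$, so $\xi$ is periodic, $|\xi|\leq1$ and $0<\zeta(T)\leq T$. The length is $rT$, while by homogeneity the distance between the endpoints is $O(r(1+T^{1/s}))$. The assumption on the length therefore gives $T=O(\Lambda^{s/(s-1)})$.

Differentiation shows that $\xi\dot\xi+s\zeta=t$, and hence that
$$D(t)\doteq\xi\dot\zeta-s\zeta\dot\xi=\xi-t\dot\xi,\qquad\dot D=(s-1)\,t\,\xi^{2s-3}.$$
So $D$ vanishes at most once in each half period, that is, between two consecutive zeros of $\xi$. The pair $(r,T)$ is a system of coordinates on an open quadrant of covectors, and in these coordinates the Jacobian of the exponential map is $r^sD(T)$. Thus the conjugate times correspond to the zeros of $D$ in $(0,T]$, and Lemma \ref{index} gives the bound on the index. (The sign of $D$ alternates at the positive zeros of $\xi$, so each half period after the first does contain a conjugate time.)

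Once the reflection is chosen, $y$ determines the value of $\xi(T)^s/\zeta(T)$, and $T$ then determines $r$. The derivative of $\xi^s/\zeta$ is $-\xi^{s-1}D/\zeta^2$. Hence this function takes each value at most twice in a half period, and the bound on the number of geodesics follows.
\end{proof}

\appendix

\section{The cohomology of spaces with an involution}

The two lemmas below belong to classical Smith theory; see \cite{AP} for the background. Let $X$ be a compact metrizable space with an action of $G=\Z_2$, and let $Z$ be the fixed set, possibly empty. We write $H_G^*$ for the \v Cech cohomology of the Borel construction, with coefficients in $\Z_2$. It is a module over $H^*(\R P^\infty)=\Z_2[\omega]$, and $H_G^*(Z)=H^*(Z)[\omega]$. We use two standard facts. The first is the Gysin exact sequence
$$H_G^i(X,Z)\xrightarrow{\ \mathrm{res}\ }H^i(X,Z)\xrightarrow{\ \mathrm{tr}\ }H_G^i(X,Z)\xrightarrow{\ \omega\ }H_G^{i+1}(X,Z).$$
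The second is Borel's localization theorem for compact spaces: every element of $H_G^*(X,Z)$ is killed by a power of $\omega$. Neither requires $X$ to have finite dimension.

\begin{lemmaa}\label{smith}
If $H_G^m(X,Z)\neq0$, then $X$ has an essential class of degree at least $m$.
\end{lemmaa}

\begin{proof}
By localization there is a nonzero $\beta\in H^i_G(X,Z)$ with $i\geq m$ and $\omega\beta=0$. Then $\beta=\mathrm{tr}(\alpha)$ for some $\alpha\in H^i(X,Z)$ outside the image of $\mathrm{res}$. Every class of $Z$ comes from $H_G^*(Z)$, so the image of the coboundary $H^{i-1}(Z)\to H^i(X,Z)$ is contained in that of $\mathrm{res}$. Hence $\alpha$ has nonzero image in $H^i(X)$. If $i=0$, then $\alpha$ is a function that is not $G$-invariant, so it is not constant.
\end{proof}

Let $G$ act on the join $Z*Z$ by $(z,z',\theta)\mapsto(z',z,1-\theta)$. We identify its fixed set $\{(z,z,\frac12)\}$ with $Z$.

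\begin{lemmaa}\label{doubling}
Suppose that there is an equivariant map $Z*Z\to X$ that is the identity on $Z$. If $Z$ has an essential class $a$ of degree $i$, then $X$ has an essential class of degree at least $2i+1$.
\end{lemmaa}

\begin{proof}
We show that $\omega^ia\in H_G^{2i}(Z)$ does not extend to $Z*Z$. Then it does not extend to $X$, so $H_G^{2i+1}(X,Z)\neq0$ and Lemma \ref{smith} applies.

Suppose that it extends. Write $Z$ as an inverse limit of finite polyhedra. By the continuity of \v Cech cohomology, the same situation occurs for one of them, so we may assume that $Z$ is a finite polyhedron. By Thom's theorem \cite{Tho}, every mod $2$ homology class of $Z$ is the image of the fundamental class of a closed smooth manifold. Pulling back, we may assume that $Z$ is a closed connected $i$-manifold, or $Z=S^0$ if $i=0$, and that $\langle a,[Z]\rangle=1$.

Now $Z*Z$ is a mod $2$ cycle of dimension $2i+1$, which is a manifold outside a set of codimension at least two. Its fixed set lies in the manifold part, with a normal bundle $\nu$ of rank $i+1$ on which $G$ acts by $-1$. Remove an invariant open tubular neighborhood of the fixed set and divide by $G$. The result is a mod $2$ chain whose boundary is the projective bundle $P(\nu)$. The pullback of $\omega^ia$ to $P(\nu)$ extends to this chain, so it vanishes on $[P(\nu)]$. On the other hand $\omega^i$ restricts to the top class of each fiber $\R P^i$, so
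$$\langle\omega^ia,[P(\nu)]\rangle=\langle a,[Z]\rangle=1 .$$
This is a contradiction.
\end{proof}

\end{document}
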